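\documentclass[reqno,11pt]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb,enumerate,hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\vep}{\varepsilon}
\newcommand{\lsm}{\lesssim}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator{\re}{Re}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
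\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\title[Ergodic waves on plane curves and VMVT]{Ergodic waves on plane curves and the subcritical asymptotic formula in Vinogradov's Mean Value Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that an ergodic stationary random field on $\R^2$ is Gaussian whenever its spectral measure is absolutely continuous on a strictly convex algebraic arc other than a parabola. The exception is necessary. We deduce a central limit theorem for Weyl sums with only two random coefficients, and the conjectured formula $J_{s,k}(X)\sim s!X^s$ for all $s<k(k+1)/2$. For the circle, the theorem says that Berry's random wave is the only ergodic field with its covariance.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Motivation}
For positive integers $s,k,X$, write $J_{s,k}(X)$ for the number of integer solutions of
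\[
x_1^j+\dots+x_s^j=y_1^j+\dots+y_s^j,\qquad 1\le j\le k,
\]
with all variables in $[1,X]$. This is the $2s$-th moment over $\T^k$ of the Weyl sum
\[
f_X(\alpha)=\sum_{n\le X}e(\alpha_1n+\dots+\alpha_kn^k).
\]
The sharp form of Vinogradov's Mean Value Theorem (VMVT) is due to Wooley \cite{W16} for $k=3$ and to Bourgain, Demeter, and Guth \cite{BDG} in general; see also \cite{W19}. It states that
\begin{equation}\label{vmvt}
J_{s,k}(X)\lsm_{s,k,\vep}X^\vep\big(X^s+X^{2s-k(k+1)/2}\big).
\end{equation}
For $s>k(k+1)/2$ the circle method turns this into an asymptotic formula. Below the critical exponent, the conjecture is that in almost every solution the $y_i$ are a permutation of the $x_i$:
\begin{equation}\label{conj}
J_{s,k}(X)=(s!+o(1))X^s,\qquad s<k(k+1)/2.
\end{equation}
The Newton--Girard identities give this for $s\le k$, and Vaughan and Wooley \cite{VW97} proved it for $s=k+1$. Wooley \cite{Wpaucity} records the conjecture and regards every case with $s\ge k+2$ as out of reach.

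Cook, Hughes, Li, Mudgal, Robert, and Yung \cite{CHLMRY} showed how solution counting of Newton--Girard type becomes a statement about Fourier supports, and used it to prove a decoupling inequality. We also argue with Fourier supports, but we need information that decoupling does not provide. Even upper bounds with no loss, which are now known for the parabola \cite{DFGGL,Du}, leave the constant in \eqref{conj} undetermined.

That constant is the $2s$-th moment of a complex Gaussian, so the underlying question is whether Weyl sums are normally distributed; see \cite{VW98} for a discussion. For quadratic sums they are not. The limit law exists, but it comes from a theta function and has a polynomial tail \cite{Marklof,CM}. We show that, among convex algebraic arcs, this phenomenon is confined to the parabola.

\subsection*{Notation}
We put $e(u)=e^{2\pi iu}$ and write $\avg$ for a normalized integral. The relation $X\lsm Y$ means $X\le CY$, where $C$ may depend on objects that have been fixed. Unlabelled norms and inner products of random variables are those of $L^2$. A \emph{complex Gaussian} is centered and rotation invariant. We write $A=\R^2$, with standard basis $e_1,e_2$. The letters $s$ and $k$ have their arithmetic meaning only in this section, Section \ref{sec:cors}, and the appendix.

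\subsection{Stationary fields with spectrum on a curve}
An \emph{arc} is the graph $\Gamma\subset\R^2$ of a real analytic algebraic function on an open interval whose second derivative does not vanish. We parametrize it by its slope. Thus $\Gamma$ is traced by $\gamma(t)$, where $\gamma'(t)$ is a nonzero multiple of $(1,t)$. Let $\Gamma_\C$ be the irreducible complex affine curve containing $\Gamma$.

A \emph{system} is a standard probability space $(\Om,\PP)$ with a measure preserving action of $A$. A function $V\in L^2(\Om)$ defines a stationary field $T_xV(\om)=V(x\om)$. Its spectral measure $\sigma_V$ is given by
\[
\langle T_xV,V\rangle=\int e(x\cdot\xi)\,d\sigma_V(\xi).
\]
Let $\HH=\HH(\Om)$ be the closed invariant subspace of those $V$ for which $\sigma_V$ is absolutely continuous with respect to arc length on $\Gamma$.

\subsection{The main result}
\begin{thm}\label{thm:main}
Let $\Gamma$ be an arc that is not contained in a parabola. If $\Om$ is ergodic, then every element of $\HH(\Om)$ is a complex Gaussian.
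\end{thm}

No independence, mixing, or moment beyond the second is assumed. The theorem has the following form for exponential sums. By the distribution of a trigonometric polynomial on $\R^2$ we mean the limit of its distributions on large balls.

\begin{cor}\label{cor:clt}
Let $\Gamma$ be as in Theorem \ref{thm:main}. Let $F_n(x)=\sum_{\xi\in\Gamma}a_{n,\xi}e(x\cdot\xi)$ be finite sums such that the measures $\sum_\xi|a_{n,\xi}|^2\delta_\xi$ converge weakly to an absolutely continuous probability measure on $\Gamma$. Then $F_n$ converges in distribution to the standard complex Gaussian.
\end{cor}

For example, let $k>l\ge1$ with $k\ne2l$, and let $|a_n|=1$. Then
\begin{equation}\label{twoparam}
X^{-1/2}\sum_{n\le X}a_ne(\alpha n^k+\beta n^l),\qquad(\alpha,\beta)\in\T^2,
\end{equation}
is asymptotically Gaussian. For $(k,l)=(2,1)$ and $a_n=1$ this is false by \cite{CM}, so the parabola has to be excluded from Theorem \ref{thm:main}.

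\begin{cor}\label{cor:vmvt}
Let $k\ge3$ and $0<p<k(k+1)$. Then
\[
\lim_{X\to\infty}X^{-p/2}\int_{\T^k}|f_X(\alpha)|^p\,d\alpha=\int_0^\infty u^{p/2}e^{-u}\,du.
\]
In particular, \eqref{conj} holds for every $k$ and every $s<k(k+1)/2$.
\end{cor}

The case of the circle concerns the random wave model of Berry \cite{Berry}.

\begin{cor}\label{cor:berry}
A real, square integrable, ergodic stationary field on $\R^2$ whose spectral measure is absolutely continuous on the unit circle is a Gaussian field. In particular, Berry's random wave is the only ergodic stationary field with its covariance function.
\end{cor}

In the same way, Corollary \ref{cor:clt} applies to real Laplace eigenfunctions on $\T^2$. They are asymptotically Gaussian whenever the angular distribution of their squared Fourier coefficients has an absolutely continuous limit. Results of this kind in \cite{Bourgain,BW} require a bound for the additive relations among lattice points on the circle. No such hypothesis is needed here.

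The prototype of Theorem \ref{thm:main} is the theorem of Foia\c{s} and Str\u{a}til\u{a} \cite{FS} that an ergodic process with continuous spectral measure on a Kronecker set is Gaussian. Parreau \cite{Parreau} extended it to independent Helson sets. Those sets satisfy no additive relations and carry no nonzero measure whose Fourier transform tends to zero. An arc has neither property, and our proof is different. It borrows the study of joinings through the divergence of nearby orbits from Ratner \cite{Ratner}, the compactness method from Avellaneda and Lin \cite{AL}, and the use of iterated commutators from the classical proof of Bieberbach's theorem.

The proof gives no rate of convergence. We therefore obtain no power saving in \eqref{conj}, and we do not reach the critical case $s=k(k+1)/2$.

Section \ref{sec:basic} computes fourth moments in $\HH$, and Section \ref{sec:sketch} outlines the argument. Section \ref{sec:rigid} replaces a counterexample by one with few self-joinings. Section \ref{sec:ridge} contains the algebra, and it is the only place where the parabola is excluded. The main lemma is proved in Section \ref{sec:mainlemma}, and the results above in Section \ref{sec:proof}. The appendix supplies the uniform integrability needed for Corollary \ref{cor:vmvt}.

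\section{Fourth moments and some basic geometric facts}\label{sec:basic}
For an interval $I$, let $V_I$ be the spectral restriction of $V\in\HH$ to $\gamma(I)$. We use three consequences of strict convexity. The chords of $\gamma(I)$ have slopes in $I$. The map $(t,t')\mapsto\gamma(t)-\gamma(t')$ is injective off the diagonal. The set $\Gamma\cap(-\Gamma)$ is finite, so $\E VV'=0$ for $V,V'\in\HH$.

If $\sigma_V$ is carried by a compact set, then for almost every $\om$ the function $x\mapsto V(x\om)$ has a smooth tempered version with Fourier support in that set. This holds for actions of any vector group. We combine it with a simple case of compensated compactness \cite{Tartar}.

\begin{lemma}\label{lem:cones}
Let $\mathcal K,\mathcal K'\subset\R^N$ be closed cones that meet only at the origin. Let $f_n,f_n'$ have compact Fourier supports in $\mathcal K,\mathcal K'$ respectively, and suppose that they converge as tempered distributions to bounded functions $f,f'$. Then $\int\phi f_n\overline{f_n'}\to\int\phi f\overline{f'}$ whenever $\widehat\phi\in C_c^\infty$.
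\end{lemma}
\begin{proof}
The pairs $(v,v')\in\mathcal K\times\mathcal K'$ with $v'-v\in\operatorname{supp}\widehat\phi$ form a bounded set. So the integrals do not change if both factors are convolved with a Schwartz function whose Fourier transform equals $1$ on a large ball. The convolved functions converge pointwise, and they obey a common polynomial bound by the uniform boundedness principle.
\end{proof}

\begin{lemma}\label{lem:wick}
If $\Om$ is ergodic, then $\HH\subset L^4$, and for $V_1,\dots,V_4\in\HH$ we have
\begin{equation}\label{wick}
\E\,V_1V_2\overline{V_3V_4}=\langle V_1,V_3\rangle\langle V_2,V_4\rangle+\langle V_1,V_4\rangle\langle V_2,V_3\rangle.
\end{equation}
\end{lemma}
\begin{proof}
Let $I,J$ be disjoint compact intervals. Apply Lemma \ref{lem:cones}, with $\phi\ge0$, to the functions $|V_I((nx)\om)|^2$ and $|V'_J((nx)\om)|^2$. The pointwise ergodic theorem gives $\|V_I\overline{V_J'}\|=\|V_I\|\|V_J'\|$. This extends to all disjoint intervals by continuity. By polarization, the spectral measure of $V_I\overline{V_J}$ is the image of $\sigma_{V_I}\times\sigma_{V_J}$ under subtraction.

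Suppose that $\sigma_V$ is carried by a compact subarc. For a dyadic partition of that subarc, write
\[
|V|^2=\sum_I|V_I|^2+\sum_{I\ne J}V_I\overline{V_J}.
\]
The terms of the second sum have mean zero and mutually singular spectral measures. As the partition is refined, this sum therefore converges in $L^2$ to a function of norm $\|V\|^2$. The first sum then converges in $L^1$. Its limit is invariant, because for $t_I\in I$
\[
\sum_I\big\|\,|T_xV_I|^2-|V_I|^2\big\|_{L^1}\le2\sum_I\|V_I\|\,\|T_xV_I-e(x\cdot\gamma(t_I))V_I\|\to0.
\]
So this limit is the constant $\|V\|^2$, and $\E|V|^4=2\|V\|^4$. Density and polarization give \eqref{wick}.
\end{proof}

\section{Sketch of the argument}\label{sec:sketch}
We suppose that Theorem \ref{thm:main} is false and reach a contradiction in four steps.

\subsection{Step 1: Few self-joinings}
We nearly maximize a measure of non-Gaussianity on $\HH$. By \eqref{wick}, its Hessian is a nonzero scalar plus a Hilbert--Schmidt operator. So an extremal field has only a finite dimensional family of nearby copies. This produces a Lie group $G$ of symmetries which accounts for all ergodic self-joinings near the diagonal.

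\subsection{Step 2: How nearby orbits diverge}
Two nearby orbits must then differ by a slowly varying element $\exp Z(x)$ of $G$. Fourier support forces the action of $Z(x)$ at the frequency $\gamma(t)$ to depend only on $x\cdot\gamma'(t)$. It follows that $Z$ is approximately a polynomial. For theta sums, it is quadratic.

\subsection{Step 3: Removing nonlinear terms}
If $\Gamma$ is not a parabola, we find an abelian subgroup of $G$ along which every such polynomial is linear, and can be absorbed by a linear change of variables in that subgroup.

\subsection{Step 4: Iteration}
Orbits that agree at one scale can now be made to agree at the next, at a negligible cost in probability. Hence a single orbit has many approximate affine symmetries. Their commutators give an approximate period, and \eqref{wick} shows that there is none.

\section{Reduction to a system with few self-joinings}\label{sec:rigid}
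A \emph{self-joining} of $\Om$ is a measure $\lambda$ on $\Om\times\Om$ that is invariant under the diagonal action and has both marginals equal to $\PP$. We regard automorphisms of $\Om$ as unitary operators. We call $\lambda$ the \emph{graph} of $g$ if $V(\om')=(gV)(\om)$ holds $\lambda$-almost everywhere for each $V$. The next proposition gives a local version of the property studied in \cite{dJR}.

\begin{prop}\label{prop:rigid}
Suppose that $\HH$ contains a non-Gaussian element for some ergodic system. Then there are
\begin{enumerate}[(i)]
\item an ergodic system $\Om$ with $\HH(\Om)\ne0$,
\item a Lie group $G$ of automorphisms of $\Om$, acting continuously and faithfully on $\HH$, with the action of $A$ in its center, and
\item a finite tuple $\bU$ of $G$-smooth vectors in $\HH$ and a number $r>0$,
\end{enumerate}
with the following property. Put $d(\lambda)^2=\int|\bU(\om)-\bU(\om')|^2\,d\lambda$. Every ergodic self-joining with $d(\lambda)\le r$ is the graph of $\exp Z$ for some $Z$ in the Lie algebra $\fg$ of $G$ with $|Z|\lsm d(\lambda)$.
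\end{prop}

\subsection{A nonlinear equation}
Regard $\HH$ as a real Hilbert space with $(V,W)=\re\langle V,W\rangle$. Write $v=\sqrt2\re V$ and $w=\sqrt2\re W$, so that $\E vw=(V,W)$. By hypothesis the function
\[
\Lambda(V)=e^{\|V\|^2/2}\,\E e^{iv}-1
\]
does not vanish identically. Fix $\zeta\in\C$ and $c>0$ such that
\[
\Phi(V)=\re(\zeta\Lambda(V))-c\,(e^{\|V\|^2}-1)
\]
has a positive supremum. Note that $\Phi(0)=0$ and that $\Phi(V)\to-\infty$ as $\|V\|\to\infty$.

The same formula defines $\Phi$ on every ergodic system. We work in a fixed ball containing a neighborhood of $\{\Phi>0\}$, and our constants do not depend on the system. By Lemma \ref{lem:wick}, the Hessian $H_V$ of $\Phi$ is a bounded Lipschitz function of $V$. Up to a bounded form of bounded rank, the second derivative of $\Lambda$ in the directions $W,W'$ is
\[
-e^{\|V\|^2/2}\,\E\Big[e^{iv}\re\big(WW'+W\overline{W'}-\langle W,W'\rangle\big)\Big].
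\]
Let $(W_i)$ be a complex orthonormal basis of $\HH$. By \eqref{wick}, the families $(W_iW_j)_{i\le j}$ and $(W_i\overline{W_j}-\delta_{ij})_{i,j}$ are each orthogonal and bounded in $L^2$. Bessel's inequality shows that $H_V+2ce^{\|V\|^2}$ has bounded Hilbert--Schmidt norm. Hence the spectral projection of $H_V$ for $[-c,c]$ has rank at most some fixed $d_0$.

A \emph{copy} of $U\in\HH$ is a function $V$, on any ergodic system, such that the fields $(T_xV)_x$ and $(T_xU)_x$ have the same law.

\begin{lemma}\label{lem:copies}
There are a nonzero $U\in\HH$, a number $r_0>0$, and numbers $n(\vep)<\infty$ with the following property. In any ergodic system, an $\vep$-separated set of copies of $U$ lying within $2r_0$ of a given copy has at most $n(\vep)$ elements.
\end{lemma}
\begin{proof}
Let $\rho>0$ be small. Ekeland's variational principle gives $V_0$ with $\Phi(V_0)\ge\frac12\sup\Phi$ and $\|\nabla\Phi(V_0)\|\le\rho$. For some $\delta=8^{-j}c$ with $1\le j\le d_0+1$, the operator $H_{V_0}$ has no spectrum in $\delta<|u|<8\delta$. Fix a smooth function $\theta$ equal to $0$ for $|u|\le2\delta$ and to $1$ for $|u|\ge6\delta$. Fourier inversion for $1-\theta$ shows that $\theta(H_V)$ is Lipschitz in $V$. Near $V_0$ it is a projection.

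Put $N_n=\nabla\Phi(V_n)$, $P_n=\theta(H_{V_n})$ and $\rho_n=\|P_nN_n\|$. Define $V_{n+1}=V_n-H_{V_n}^{-1}P_nN_n$, with the inverse taken on the range of $P_n$. Then
\[
N_{n+1}=(1-P_n)N_n+O(\rho_n^2),\qquad\rho_{n+1}\lsm\rho_n^2+\rho_n\|N_{n+1}\|.
\]
For small $\rho$ the sequence $V_n$ converges geometrically to some $U\ne0$ satisfying
\begin{equation}\label{ridgeeq}
\theta(H_U)\nabla\Phi(U)=0,\qquad\|\nabla\Phi(U)\|\le2\rho.
\end{equation}

Let $\Om_U$ be the factor generated by $U$. Conditional expectation onto $\Om_U$ preserves $\HH$, so the orthogonal complement of $\HH(\Om_U)$ in $\HH$ is orthogonal to all of $L^2(\Om_U)$. Hence $\HH(\Om_U)$ contains $\nabla\Phi(U)$ and is invariant under $H_U$. It follows that \eqref{ridgeeq} can be checked in $\Om_U$, and so it holds for every copy of $U$.

Let $V',V''$ be copies within $2r_0$ of a copy $V$, and put $W=V'-V''$. Subtracting their equations gives
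\[
\|\theta(H_V)H_VW\|\lsm(r_0+\rho)\|W\|.
\]
For small $r_0$ and $\rho$ this implies $\|W\|\le2\|\Pi W\|$, where $\Pi$ is the spectral projection of $H_V$ for $[-c,c]$. Since $\Pi$ has rank at most $d_0$, the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop:rigid}}
We first adjoin all nearby copies. Given a copy $V$ and $\vep>0$, choose an ergodic extension that maximizes the size of an $\vep$-separated set of copies in the open ball of radius $r_0$ about $V$. Any copy in that ball, in any further ergodic extension, lies within $\vep$ of this set. Build a countable tower of ergodic extensions in which this is done for every $\vep=1/m$ and for a countable dense set of copies at every level. In the inverse limit, consider the closure of the set of copies from finite levels. No ergodic extension contains a new copy at distance less than $r_0$ from this closure.

Let $\cS$ be the set of copies in the inverse limit that are joined to $U$ by a finite chain of copies with steps shorter than $r_0$. It is $A$-invariant because $A$ is connected. Let $\Om_*$ be the factor that it generates. Every ergodic extension of $\Om_*$ has an ergodic joining over $\Om_*$ with the inverse limit. So in every such extension, the chain class of $U$ is still $\cS$.

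Consider an ergodic self-joining of $\Om_*$ in which the two copies of $U$ are at distance less than $r_0$. They have the same chain class, so the two copies of $\cS$ coincide. The joining is therefore the graph of an element of the centralizer $G_*$ of the action.

The group $G_*$ is locally compact in the strong operator topology. Indeed, suppose that $\|gU-U\|\le r_0/2$ and that $V$ is joined to $U$ by a chain of length $n$. Then $g^{\pm1}V$ is joined to $U$ by a chain of length $n+1$, and the set of such copies is totally bounded by Lemma \ref{lem:copies}. Since $\cS$ generates $\Om_*$, the set of these $g$ is compact.

We now use the Gleason--Yamabe theorem \cite{Tao}. It gives an open subgroup $G'$ of $G_*$ such that every neighborhood of the identity contains a compact normal subgroup $K_0$ of $G'$ with $G'/K_0$ a Lie group. The action of $A$ lies in $G'$. Choose $U=U_1,\dots,U_m\in\cS$ and $0<r_1<\min(r_0,\|U\|)/10$ such that
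\[
\mathcal N=\{g:\max_i\|gU_i-U_i\|\le5r_1\}
\]
is a compact subset of $G'$. Choose $K_0$ to move each $U_i$ by at most $r_1$. Let $\Om$ be the factor generated by the $K_0$-invariant elements of $\HH(\Om_*)$. Then $G'$ induces on $\Om$ a Lie group $G$ that is faithful on $\HH(\Om)$.

Choose smooth vectors $V_i\in\HH(\Om)$ with $\|V_i-U_i\|\le2r_1$, and include them in $\bU$. An ergodic self-joining of $\Om$ with $d(\lambda)\le r_1$ lifts to an ergodic self-joining of $\Om_*$. The lift is the graph of an element of $\mathcal N$. By faithfulness and compactness, we can add finitely many smooth vectors to $\bU$ so that $g\mapsto g\bU$ is an immersion and only the identity in the image of $\mathcal N$ fixes $\bU$. The conclusion then holds for small $r$.\qed

\section{Ridge maps and the geometry of the curve}\label{sec:ridge}
Fix $\Om$, $G$, $\bU$ and $r$ as in Proposition \ref{prop:rigid}, and assume that $\Gamma$ is not contained in a parabola. Lines meet $\Gamma$ in null sets, so we may regard $A$ as a central subalgebra of $\fg$.

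\subsection{Spectra of abelian subalgebras}
Let $\fa\subset\fg$ be an abelian subalgebra, and let $\fg_\fa$ be its centralizer. The spectral theorem for $A\times\fa$ gives
\[
\HH=\int^\oplus\HH_y\,d\sigma(y),\qquad y=(t,\xi)\in\R\times\fa^*.
\]
Here $\sigma$ is a probability measure with absolutely continuous $t$-marginal, and $(x,h)\in A\times\fa$ acts on $\HH_y$ by $e(x\cdot\gamma(t)+\langle\xi,h\rangle)$. The centralizer of $\fa$ in $G$ acts on the fibers. Let $\fk_y$ be the ideal of $\fg_\fa$ that acts trivially on $\HH_y$. By faithfulness, the intersection of the $\fk_y$ over any conull set is zero. An element $P\in\fa$ lies in $\fk_y$ exactly when $\langle\xi,P\rangle=0$.

When $\fa=A$ we write $\fk_t$. If one of these decompositions refines another, an element of both centralizers acts trivially on a fiber exactly when it acts trivially on almost all of the finer fibers above it. We use this without comment.

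A finite measure on $\fa^*$ is a countable sum of measures, each of which is carried by an irreducible variety $S$ and gives no mass to proper subvarieties of $S$. To see this, remove the atoms, then the curves of positive measure, and so on. We call these varieties the \emph{pieces} of the measure. Applied to the $\xi$-marginal of $\sigma$, this assigns to almost every $\xi$ a piece $S$ of which it is a smooth point. Let $T_\xi\subset\fa^*$ be the tangent space to $S$ at $\xi$, and let $T_\xi^\perp\subset\fa$ be its annihilator. A linear projection maps each piece dominantly to a piece of the image measure. By generic smoothness, it maps almost every tangent space onto the corresponding tangent space.

A multilinear map $B:\fa^j\to\fg_\fa$ is a \emph{ridge map on $\fa$} if, for almost every $y$,
\[
B(P_1,\dots,P_j)\in\fk_y\quad\text{whenever some }P_i\in T_\xi^\perp.
\]
Since $\fk_y$ is an ideal, the commutator of two values of $B$ is a ridge map with $2j$ arguments.

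We call $\fa$ \emph{admissible} if it has the following two properties.
\begin{enumerate}[(a)]
\item There are cones $\cT(t)=-\cT(t)\subset\fa^*$ with $\cT(t)\cap\cT(t')=\{0\}$ for $t\ne t'$, such that $T_\xi\subset\cT(t)$ and $\xi-\xi'\in\cT(t)$ for all $(t,\xi),(t,\xi')$ in some conull set.
\item The set $\{\xi\ne0\}$ has positive measure. For some $0<\vartheta\le1$, it is up to a null set an increasing union of sets on each of which $|t-t'|\lsm|\xi-\xi'|^\vartheta$.
\end{enumerate}
The algebra $A$ is admissible, with $\cT(t)=\R(1,t)$.

\begin{prop}\label{prop:algebra}
There is an admissible $\fa$ such that every bilinear ridge map on $\fa$ is zero and every linear ridge map on $\fa$ takes values in $\fa$.
\end{prop}

\begin{lemma}\label{lem:extend}
Let $\fa$ be admissible, and let $B$ be a $j$-linear ridge map on $\fa$ with commuting values. Then the span $\fa'$ of $\fa$ and these values is admissible. For almost every $\xi'$, with $\xi=\xi'|_\fa$, we have $T_\xi^\perp\subset T_{\xi'}^\perp$ and
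\begin{equation}\label{star}
B(P_1,\dots,P_j)\in T_{\xi'}^\perp+\fa\quad\text{whenever some }P_i\in T_\xi^\perp.
\end{equation}
\end{lemma}
\begin{proof}
Identify $\xi'$ with $(\xi,\zeta)$, where $\zeta=\xi'\circ B$. The ridge property gives $\zeta\in T_\xi^{\otimes j}$ almost everywhere. Let $S'$ be a piece lying over a piece $S$, and let $f$ be a polynomial vanishing on $S$. Then $f(\xi)$ vanishes on $S'$, and so does each contraction of $\zeta$ with $df(\xi)$. Differentiating, we see that every $(v,w)\in T_{\xi'}$ has $v\in T_\xi$, and has $w\in T_\xi^{\otimes j}$ if $v=0$. These are the dual forms of the two stated inclusions.

For (a), let the new cone consist of all $(v,w)$ with $0\ne v\in\cT(t)$, together with all $(0,w)$ such that $w\in T^{\otimes j}$ for some subspace $T\subset\cT(t)$. For (b), note that if $\xi=0$ has positive measure then $T_0=0$, and so $\zeta=0$ almost everywhere on that set.
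\end{proof}

\subsection{The case of a quartic ridge map}
\begin{lemma}\label{lem:deep}
If there is a nonzero $4$-linear ridge map on $A$, then some admissible algebra has no nonzero bilinear ridge map.
\end{lemma}
\begin{proof}
For $l\ge3$, an \emph{$l$-curve} is a nonzero polynomial $D:\R\to\fg$ of degree at most $2l-2$ such that, for almost every $t$, the image of $D(s)$ modulo $\fk_t$ is divisible by $(s-t)^{l+1}$. Put $x_s=(s,-1)$. The given map $B$ satisfies
\[
B(x_1,\dots,x_4)\equiv B(e_1,\dots,e_1)\prod_i\big(x_i\cdot(1,t)\big)\pmod{\fk_t}.
\]
So $B(e_1,\dots,e_1)\ne0$, and $B(x_s,x_s,x_s,x_s)$ is a $3$-curve.

If the values of an $l$-curve span a space of dimension $d$, then $D(t),\dots,D^{(d-1)}(t)$ span it for all but finitely many $t$. This space is not contained in almost every $\fk_t$, so $l+1<d\le\dim\fg$. Fix an $l$-curve $D$ with $l$ maximal.

Suppose that a $\fg$-valued polynomial $R(s,s')$ has degree at most $2l-2$ in each variable, and is divisible modulo almost every $\fk_t$ by $(s-t)^l(s'-t)^l$. Then $R=0$. Otherwise we could divide $R$ by the largest possible power of $s-s'$ and set $s'=s$, obtaining a $(2l-1)$-curve.

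Taking $R=[D(s),D(s')]$ shows that the values of $D$ span an abelian algebra $\fa$. Identify $\xi\in\fa^*$ with the polynomial $\langle\xi,D(s)\rangle$. Almost everywhere it has a zero of order at least $l+1$ at $t$. Differentiate these $l+1$ equations on the pieces of the joint measure of $(t,\xi)$. We find that every element of $T_\xi$ has a zero of order at least $l$ at $t$. Let $\cT(t)$ be the space of polynomials with such a zero. Since $2l>2l-2$, this gives (a). Hermite interpolation at $t$ and $t'$ gives $|\xi|\lsm|t-t'|^{-2l-1}|\xi-\xi'|$ for bounded $t,t'$, and hence (b).

Finally, $D^{(i)}(t)\in T_\xi^\perp$ for $i<l$. So for any bilinear ridge map $B'$ on $\fa$ we may take $R=B'(D(s),D(s'))$, and $B'=0$.
\end{proof}

\subsection{The remaining case}
\begin{lemma}\label{lem:shallow}
If every $4$-linear ridge map on $A$ is zero, then some admissible algebra has no nonzero bilinear ridge map.
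\end{lemma}
\begin{proof}
Every ridge map on $A$ with more than four arguments also vanishes, as we see by fixing some arguments. Consider admissible algebras $\fa$ spanned by the values of a list of multilinear maps $D_i:A^{j_i}\to\fa$ with the following properties.
\begin{itemize}
\item $D_1$ is the inclusion of $A$, and $j_i\ge2$ for $i\ge2$.
\item Each $D_i$ with $j_i=2$ is a ridge map on $A$.
\item Almost everywhere, if an argument of $D_i$ is orthogonal to $(1,t)$, then its value lies in the sum of $T_\xi^\perp$ and the span of the values of $D_1,\dots,D_{i-1}$.
\end{itemize}
The algebra $A$ is an example. If $B$ is a nonzero ridge map on such an algebra, then the lexicographically first nonzero composite $B(D_{i_1},\dots,D_{i_j})$ is a ridge map on $A$. It therefore has at most three arguments. In particular there are no nonzero $4$-linear ridge maps on $\fa$, so every bilinear ridge map $B$ has commuting values. We may then append the maps $B(D_i,D_{i'})$ to the list in lexicographic order. Lemma \ref{lem:extend} shows that all the properties persist.

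Choose $\fa$ of this kind with maximal dimension. Then every bilinear ridge map $B$ takes values in $\fa$. Suppose that $B\ne0$. Its first nonzero composite has at most three arguments, so $B$ is nonzero on $\fa\times A$ or on $A\times\fa$. By symmetry assume the former. For the least $i$ with $B(D_i,D_1)\ne0$, this composite is a ridge map on $A$, and so $j_i\le2$.

Choose a piece on which some value of this composite is not identically zero, and let $S$ be its complexification. Restriction to $A$ is a dominant map $\pi:S\to\Gamma_\C$, and the slope $t$ is a rational function on $S$. The tensor $\beta_\xi=\xi\circ B$ lies in $T_\xi\otimes T_\xi$ at every smooth point of $S$. For $P\in\fa$, the vector field $X_P=\beta_\xi(dP,\cdot)$ is linear in $\xi$ and tangent to $S$. Its complex flow preserves $S$ and the smooth locus of $S$.

\smallskip\emph{Case 1: $i=1$.}
On $S$ we have $X_{e_2}=tX_{e_1}$ and $X_{e_1}t\not\equiv0$. All iterated brackets of these two fields are rational multiples of $X_{e_1}$. So a general orbit $\mathcal O$ of the complex group that they generate is a homogeneous Riemann surface, on which $\pi$ is not constant. It is therefore $\C$ or $\C^*$. It carries two linearly independent complete holomorphic vector fields. Hence $\mathcal O\cong\C$, and in a coordinate $\tau$ the two fields span the same space as $\partial_\tau$ and $\tau\partial_\tau$. Their ratio $t$ is then a M\"obius function of $\tau$.

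The restrictions to $\mathcal O$ of the elements of $\fa$ span a finite dimensional space of entire functions that is invariant under $\tau\partial_\tau$. They are therefore polynomials. So $\psi=\pi|_{\mathcal O}$ satisfies
\[
\psi'(\tau)=R(\tau)(v_0+\tau v_1),
\]
where $R$ is a polynomial and $v_0,v_1$ are independent vectors. The slope determines $\tau$, so $\psi$ is the normalization of $\Gamma_\C$. Hence $\pi$ factors through $\psi$ on the smooth locus of $S$.

Suppose that $R(\tau_0)=0$. Then $d\pi$ vanishes on the whole tangent space of $S$ at the point $\tau_0$ of $\mathcal O$. So $X_{e_1}$ and $X_{e_2}$ both vanish there, which is impossible on an orbit of dimension one. Thus $R$ is constant and $\Gamma_\C$ is a parabola, contrary to our assumption.

\smallskip\emph{Case 2: $i>1$ and $j_i=2$.}
Now $B(A,A)=0$, so $\beta_\xi(dt,dt)=0$. Put $\nu=D_i(e_1,e_1)$ and $x_s=(s,-1)$. As a function on $S$, the element $P=D_i(x_s,x_s)$ equals $\nu(s-t)^2$. Therefore
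\[
X_P=(s-t)^2\beta_\xi(d\nu,\cdot)-2\nu(s-t)\beta_\xi(dt,\cdot),\qquad X_Pt=(s-t)^2\beta_\xi(d\nu,dt).
\]
By the choice of $S$, the function $\beta_\xi(d\nu,dt)$ is not identically zero.

Take $s$ general. Then the fiber $F=\pi^{-1}(\gamma(s))$ is nonempty, smooth points of $S$ are dense in $F$, and $t$ is regular near $F$. The first formula shows that $X_P$ vanishes on $F$. Near a smooth point of $S$ in $F$, the two formulas show that $X_P$ sends multiples of $(t-s)^n$ to multiples of $(t-s)^{n+1}$ for every $n\ge0$. So $X_P$ is nilpotent on the finite dimensional space of restrictions of $\fa$ to $S$, and its trajectories in $S$ are polynomial. A general trajectory projects to a nonconstant polynomial map $\C\to\Gamma_\C$. Such a map is surjective, so the trajectory meets $F$. This is impossible because $F$ consists of fixed points.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:algebra}]
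By Lemmas \ref{lem:deep} and \ref{lem:shallow}, there is an admissible algebra with no nonzero bilinear ridge map. Choose such an algebra $\fa$ of maximal dimension, and let $L$ be a linear ridge map on it. The values of $L$ commute, since their commutator is a bilinear ridge map. So $\fa'=\fa+L\fa$ is admissible.

Let $B$ be a bilinear ridge map on $\fa'$. By Lemma \ref{lem:extend}, $B(P,P')$ is a ridge map on $\fa$, and so it vanishes. By \eqref{star}, $B(LP,P')$ and $B(P,LP')$ are then ridge maps on $\fa$, and so they vanish. The same now applies to $B(LP,LP')$. Hence $B=0$, and maximality gives $\fa'=\fa$.
\end{proof}

Fix $\fa$ as in Proposition \ref{prop:algebra}. Let $\MM$ be the closed group of all $M\in GL(\fa)$ whose transpose preserves every piece. Its Lie algebra consists of the maps $L$ with $L^T\xi\in T_\xi$ almost everywhere. These are exactly the linear ridge maps.

\section{The main lemma}\label{sec:mainlemma}
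The vector group $\VV=A\times\fa$ acts ergodically on $\Om$. Passing to a topological model, we may assume that $\Om$ is a compact metric space and that the action is continuous. For $0<\kappa<1$, put $\kappa'=\vartheta\kappa/2$ and
\[
Q_b=\{(x,h)\in\VV:|x|\le b^{\kappa'},\ |h|\le b\}.
\]
The pointwise ergodic theorem holds along these sets. By Egorov's theorem, given any countable family of integrable functions, there is a set $\Om_0$ of positive measure on which the averages of each function over $Q_b$ converge uniformly as $b\to\infty$.

We take the family to contain a dense set of continuous functions $\Psi$, and the functions $|V-\Psi|^4$ for countably many $V\in\HH$. These $V$ include the components of $\bU$ and their derivatives, a dense subset of $\HH$, and the spectral restrictions and rational translates used below. The family also contains two functions named in Lemma \ref{lem:periods}.

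We say that $\om,\om'$ are \emph{$(b,\vep)$-matched} if some $M\in\MM$ with $|M-1|\le b^{-\kappa}$ satisfies
\[
\avg_{(x,h)\in Q_b}|\bU((x,Mh)\om)-\bU((x,h)\om')|^2\le\vep^2.
\]

\begin{lemma}\label{lem:main}
There are constants $C_0$ and $p$, independent of $\kappa$, with the following property. Let $K\ge2$ and $\eta>0$. Let $\vep$ be sufficiently small, and let $b$ be sufficiently large in terms of $\vep$. Suppose that $\om,\om'\in\Om_0$ are $(b,\vep)$-matched. Then there are $M'\in\MM$ with $|M'-1|\le2b^{-\kappa}$, and a polynomial $Z_1:A\to\fg$ of degree at most $p$ with coefficients at most $C_0\vep$, such that
\begin{equation}\label{mainest}
\avg_{(x,h)\in Q_{2Kb}}\big|\big(\bU+Z_1(b^{-\kappa'}x)\bU\big)((x,M'h)\om)-\bU((x,h)\om')\big|^2<(\eta\vep)^2.
\end{equation}
\end{lemma}

The point is that $Z_1$ does not depend on the long variable $h$.

\subsection{Proof of Lemma \ref{lem:main}}
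\subsubsection{Limiting joinings}
Fix $\vep$, and take matched pairs $\om_n,\om_n'\in\Om_0$ with scales $b_n\to\infty$ and matrices $M_n$. For $z=(x,h)\in\VV$, put
\[
\om_n(z)=(b_n^{\kappa'}x,b_nM_nh)\om_n,\qquad\om_n'(z)=(b_n^{\kappa'}x,b_nh)\om_n'.
\]
Along a subsequence, the image of Lebesgue measure under $z\mapsto(z,\om_n(z),\om_n'(z))$ converges vaguely to $\int\delta_z\otimes\lambda_z\,dz$. Since $M_n\to1$, almost every $\lambda_z$ is invariant under the diagonal action of $\VV$. The marginals of $\lambda_z$ average to $\PP$ over each $Q_R$, so by ergodicity they equal $\PP$.

Approximation by continuous functions shows that a product of at most four functions from our countable set, evaluated at $\om_n(z)$ or $\om_n'(z)$, converges as a tempered distribution in $z$ to its $\lambda_z$-integral. Define $J_z$ on $\HH$ by
\[
\langle V,J_zV'\rangle=\int V(\om)\overline{V'(\om')}\,d\lambda_z.
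\]
This is a contraction that commutes with $\VV$, so it decomposes into contractions $J_z(y)$ on the fibers. Put
\[
N_y=A\times T_\xi^\perp\quad\text{if }\xi\ne0,\qquad N_y=(1,t)^\perp\times\fa\quad\text{if }\xi=0.
\]
By (a), we have $N_y+N_{y'}=\VV$ whenever $t\ne t'$.

\subsubsection{Consequences of Fourier support}
We prove two claims.
\begin{enumerate}[(I)]
\item For almost every $y$, the function $z\mapsto J_z(y)$ is invariant under translation by $N_y$.
\item For almost every $z$, almost every $A$-ergodic component of $\lambda_z$ induces the operator $J_z$ on $\HH$.
\end{enumerate}

Exhaust $\sigma$ by a sequence of compact sets $Y$ inside the conull set in (a). We take each $Y$ to be a finite disjoint union of compact sets, each lying over smooth points of a single piece. We also require the estimate in (b) to hold on $Y\cap\{\xi\ne0\}$. It suffices to test both claims on vectors $V,V'$ with spectrum in one such $Y$. For $\tau\subset Y$, the function
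\begin{equation}\label{fn}
z\mapsto V_\tau(\om_n(z))\overline{V_\tau'(\om_n'(z))}
\end{equation}
has Fourier support among the points
\begin{equation}\label{freq}
\Big(b_n^{\kappa'}(\gamma(t)-\gamma(t')),\ b_n(M_n^T\xi-\xi')\Big),\qquad(t,\xi),(t',\xi')\in\overline\tau.
\end{equation}

For (I), let $\tau$ be the part of $Y$ in a small dyadic cube containing $y_0=(t_0,\xi_0)$. Both $M_n^T\xi$ and $\xi'$ lie on the piece through $\xi_0$. So the second component of \eqref{freq} lies in a cone that shrinks to $T_{\xi_0}$ as $\tau$ shrinks and $n\to\infty$. The first lies in a cone that shrinks to $\R(1,t_0)$. If $\xi_0\ne0$ and the second component stays bounded, then $|\xi-\xi'|\lsm b_n^{-\kappa}$, and by (b) the first component tends to zero.

The limit of \eqref{fn} is $\int_\tau\langle V(y),J_z(y)V'(y)\rangle\,d\sigma(y)$. Divide by $\sigma(\tau)$ and let $\tau$ shrink. By martingale convergence, for almost every $y_0$ the bounded function $z\mapsto\langle V(y_0),J_z(y_0)V'(y_0)\rangle$ has Fourier support in $N_{y_0}^\perp$. It is therefore $N_{y_0}$-invariant. This proves (I).

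For (II), let $\tau$ be the part of $Y$ over an interval $I$. Let $I$ shrink to $t_0$ and $n\to\infty$. Every limiting direction of the vectors $M_n^T\xi-\xi'$ lies in $\cT(t_0)$. Indeed, if $\xi$ and $\xi'$ have different limits, this is the second condition in (a). If they have the same limit, the direction is a tangent vector.

Consequently, if $I$ and $I'$ are small intervals about two distinct points, then for large $n$ the sets \eqref{freq} lie in two fixed closed cones that meet only at the origin. Let $\rho_I$ be the conditional expectation of $V_I(\om)\overline{V_I'(\om')}$, under $\lambda_z$, onto the $A$-invariant functions. Apply Lemma \ref{lem:cones} to the functions \eqref{fn} for $I$ and $I'$, replacing $V,V'$ in the second by $T_xV,T_xV'$. Averaging over $x$ shows that $\rho_I$ and $\rho_{I'}$ are uncorrelated.

We have $|\rho_I|\le\|V_I\|\|V_I'\|$, and $\rho_I$ is additive in $I$ by spectral orthogonality in each ergodic component. So $\rho_I$ and $\rho_{I'}$ are uncorrelated for all disjoint intervals. For any partition into intervals, the variance of $\sum_I\rho_I$ is thus at most $\sum_I\|V_I\|^2\|V_I'\|^2$. This tends to zero as the partition is refined, which proves (II).

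\subsubsection{Growth of the distance}
Write $d(z)=d(\lambda_z)$. Then $\avg_{Q_1}d^2\le\vep^2$. Suppose that $d(z)\le r$. By (II) and Proposition \ref{prop:rigid},
\begin{equation}\label{JZ}
J_z=\exp Z(z),\qquad|Z(z)|\lsm d(z).
\end{equation}
Since $J_z$ commutes with $\fa$, we have $Z(z)\in\fg_\fa$ once $r$ is small enough. Next,
\[
d(z)^2=\int d_y(z)^2\,d\sigma(y),\qquad d_y(z)^2=2|\bU(y)|^2-2\re\langle\bU(y),J_z(y)\bU(y)\rangle.
\]
There is a function $a\in L^2(\sigma)$ such that $d_y(z)\le a(y)d(z)$. This follows from \eqref{JZ} and the smoothness of $\bU$ if $d(z)\le r$, and from $d_y(z)\le2|\bU(y)|$ otherwise.

Choose $\eta_0>0$ such that $a^2$ has integral at most $1/2$ over every set of measure at most $\eta_0$. Let $\sigma(Y')\ge1-\eta_0$. Then $d(z)^2\le2\int_{Y'}d_y(z)^2\,d\sigma$. By (I) and Fubini's theorem, for almost every $z$ and any balls $W_y\subset N_y$,
\begin{equation}\label{submean}
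d(z)^2\le2\int_{Y'}a(y)^2\avg_{w\in W_y}d(z+w)^2\,d\sigma(y).
\end{equation}

Apply this twice, with balls of radius $1/4$ about the origin. The $t$-marginal has no atoms, so by discarding sets of measure $\eta_0$ we can make the two subspaces $N_y,N_{y'}$ uniformly transverse. The sum $w+w'$ then has bounded density. Hence $d(z)\lsm\vep$ for almost every $|z|\le1/2$.

A unit vector is orthogonal to $N_y$ for at most one value of $t$. By compactness of the sphere, there is $\eta_1>0$ with the following property. If $|z|\le(1+\eta_1)R$, then $z+N_y$ meets the open ball of radius $R$ for all $y$ outside a set of measure $\eta_0$. So \eqref{submean} shows that the essential supremum of $d$ grows by a bounded factor when $R$ is replaced by $(1+\eta_1)R$. We conclude that
\begin{equation}\label{growth}
d(z)\lsm\vep(1+|z|)^p\quad\text{almost everywhere},
\end{equation}
with constants that depend only on $\bU$, $r$ and $\fa$.

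\subsubsection{Linearization}
Suppose that the lemma fails for a sequence $\vep_m\to0$. For each $m$, apply the above to a sequence of counterexamples with $b_n\to\infty$, and obtain $Z_m(z)$ from \eqref{JZ}. By \eqref{growth}, it is defined on balls whose radii tend to infinity. Along a subsequence, $Z_m/\vep_m$ converges weakly on every ball to a function $Z_\infty$ with $|Z_\infty(z)|\lsm(1+|z|)^p$.

For smooth vectors $V,V'$ and almost every $y$, consider the functional
\[
\ell(Z)=\re\langle(ZV)(y),V'(y)\rangle.
\]
These functionals span the annihilator of $\fk_y$ in $\fg_\fa^*$. By (I) and Taylor expansion, $\ell(Z_m/\vep_m)$ differs from an $N_y$-invariant function by $o(1)$, locally uniformly. Thus $Z_\infty$ modulo $\fk_y$ is $N_y$-invariant.

Choose two finite sets of such points $y$, with no value of $t$ in common, so that the functionals from each set span $\fg_\fa^*$. Let $\ell$ come from a point $y$ of the first set and $\ell'$ from a point $y'$ of the second. In suitable linear coordinates, an $N_y$-invariant function and an $N_{y'}$-invariant function depend on disjoint sets of variables. So $\ell(Z_m)\ell'(Z_m)/\vep_m^2$ converges weakly to $\ell(Z_\infty)\ell'(Z_\infty)$. By bilinearity this holds for all $\ell,\ell'\in\fg_\fa^*$. Therefore $Z_m/\vep_m\to Z_\infty$ strongly in $L^2_{\mathrm{loc}}$.

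The Fourier support of $Z_\infty$ lies in the union of the spaces $N_y^\perp$ over the first set, and also in the union over the second. These unions meet only at the origin, so $Z_\infty$ is a polynomial. Its degree is at most $p$ and its coefficients are bounded.

At each point, the second derivative of $Z_\infty$ in the $\fa$ directions is a bilinear ridge map, and so it vanishes. The mixed derivatives in $A$ and $\fa$ lie in almost every $\fk_y$, because each $N_y$ contains $A$ or $\fa$. So they vanish too. Hence
\[
Z_\infty(x,h)=Z'(x)+Lh,
\]
where $L$ is a linear ridge map. By Proposition \ref{prop:algebra}, $L$ lies in the Lie algebra of $\MM$.

For the counterexamples belonging to $\vep_m$, put $Z_1=\vep_mZ'$ and $M'=M_n\exp(\vep_mL/b_n)$. As $n\to\infty$, the left side of \eqref{mainest} tends to
\[
\avg_{(x,h)\in Q_{2K}}\big\|\exp(\vep_mLh)\big(\bU+\vep_mZ'(x)\bU\big)-\exp(Z_m(x,h))\bU\big\|^2.
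\]
This is $o(\vep_m^2)$. So \eqref{mainest} holds for large $m$ and $n$, which is a contradiction.\qed

\section{Proof of Theorem \ref{thm:main} and its corollaries}\label{sec:proof}
\subsection{Pigeonholing}
\begin{prop}\label{prop:entropy}
There is a constant $C_1$, independent of $\kappa$, with the following property. For every sufficiently small $\vep$, there are arbitrarily large $b$ and sets $E\subset\Om_0$ with $\PP(E)\ge b^{-C_1\kappa}$ in which any two points are $(b,\vep)$-matched.
\end{prop}
\begin{proof}
Let $b_0$ be large. Since $L^2(Q_{b_0})$ is separable, there is a set of positive measure in $\Om_0$ in which any two points are $(b_0,\vep)$-matched with $M=1$.

Suppose that $E$ is a matched set at scale $b$, and fix $\om\in E$. Lemma \ref{lem:main} gives data $(M',Z_1)$ for each $\om'\in E$. Divide the possible data into cells in which $M'$ varies by at most $\frac12(Kb)^{-\kappa}$ and $Z_1$ varies by at most $\eta\vep$ on $|x|\le(2K)^{\kappa'}$. Here $\eta$ is a small constant. The number of cells is at most $C_2K^{C_2\kappa}$, where $C_2$ does not depend on $K$, $\kappa$ or $\vep$. The points that admit data in a given cell form a measurable set, since \eqref{mainest} is an open condition.

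Let $\om',\om''$ have data $(M',Z_1')$ and $(M'',Z_1'')$ in the same cell, and put $M=(M'')^{-1}M'$. By \eqref{mainest} and the triangle inequality, the root mean square over $Q_{Kb}$ of
\[
\bU((x,Mh)\om'')-\bU((x,h)\om')
\]
is $O(\eta\vep)$. So for small $\eta$ these points are $(Kb,\vep)$-matched. Choose $K$ with $K^\kappa\ge C_2$, keep the cell of largest measure, and iterate. The result follows with $C_1=C_2+2$.
\end{proof}

\subsection{Absence of approximate periods}
The closure of $\exp\fa$ in $G$ is the product of a vector space and a torus. Let $h\mapsto\bar h$ be the resulting linear map from $\fa$ to that vector space. Applying Proposition \ref{prop:rigid} to graphs, we see that $\{g:\|g\bU-\bU\|\le r\}$ is compact. So there is $C_3$ such that
\begin{equation}\label{proper}
\|\exp(h)\bU-\bU\|>r\quad\text{whenever }|\bar h|\ge C_3.
\end{equation}

The kernel $\fa_0$ of $h\mapsto\bar h$ acts through a compact group, so $\xi|_{\fa_0}$ takes countably many values. By (b), $\fa_0\ne\fa$. Suppose that $L$ is in the Lie algebra of $\MM$ and that $L\fa\subset\fa_0$. Then $L^T\xi\in\cT(t)$ takes countably many values, and each nonzero value can occur for only one $t$. So $L^T\xi=0$ almost everywhere, and $L=0$. It follows that for $M\in\MM$ near the identity,
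\begin{equation}\label{twist}
\sup_{|h|\le1}|\overline{(M-1)h}|\gtrsim|M-1|.
\end{equation}

For an affine map $\varphi(u)=Mu+h$ of $\fa$, define
\[
D_\varphi(\om)^2=\avg_{|x|\le b^{\kappa'},\,|u|\le b/2}|\bU((x,\varphi(u))\om)-\bU((x,u)\om)|^2.
\]

\begin{lemma}\label{lem:periods}
There is $c_0>0$, independent of $\kappa$, such that the following holds for large $b$ and all $\om\in\Om_0$ outside a set of measure $O(b^{-c_0})$. If
\[
|M-1|\le b^{c_0-1},\qquad|h|\le b^{c_0},\qquad|\bar h|\ge C_3,
\]
then $D_\varphi(\om)\ge r/10$.
\end{lemma}
\begin{proof}
The part of $\bU$ with $\xi=0$ does not contribute to $D_\varphi$. Let $\bU_1$ be the remaining part. Choose a spectral restriction $\bV$ of $\bU_1$ to a bounded set on which the estimate in (b) holds, so that the $t$-marginal of its spectral measure has bounded density and $\|\bU_1-\bV\|$ is a sufficiently small multiple of $r$. By Sobolev's inequality, the function $V^*(\om)=\sup_{|u|\le1}|\nabla_u\bV((0,u)\om)|$ is in $L^2$. We include $|\bU_1-\bV|^2$ and $(V^*)^2$ in the family defining $\Om_0$. It then suffices to prove the lower bound $r/5$ for the quantity $D'_\varphi$ obtained by replacing $\bU$ with $\bV$.

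Fix $\varphi$. For each $u$, at least one of the two vectors $h\pm(M-1)u$ satisfies the hypothesis of \eqref{proper}. Hence $\E(D'_\varphi)^2\ge r^2/4$. By \eqref{wick}, the covariance of $|W|^2$ and $|W'|^2$ is $|\langle W,W'\rangle|^2$ for $W,W'\in\HH$. Let $\sigma'$ be the sum of the spectral measures of the components of $\bV$. Expanding the variance and averaging in one of the two variables $u$, we obtain
\[
\operatorname{Var}\big((D'_\varphi)^2\big)\lsm(\sigma'\times\sigma')\{|\xi-\xi'|\le1/b\}\lsm b^{-\vartheta}.
\]
So $D'_\varphi\ge r/4$ outside a set of measure $O(b^{-\vartheta})$.

Choose $b^{O(c_0)}$ of the maps under consideration so that every other one is within $b^{-c_0}$ of a chosen one on $|u|\le b/2$. On $\Om_0$, the bound for $V^*$ shows that this replacement changes $D'_\varphi$ by $O(b^{-c_0})$. For small $c_0$, a union bound finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
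Suppose that the theorem is false, so that the constructions above apply. We choose $\kappa$ small, then $\vep$ small, and then $b$ large. Let $E$ be the set from Proposition \ref{prop:entropy}, with the exceptional set of Lemma \ref{lem:periods} removed. If $C_1\kappa<c_0$, then $\PP(E)\ge\frac12b^{-C_1\kappa}$.

Put $R=\lfloor b^{\kappa/10}\rfloor$, and define $N$ by $R^{N+1}\le b<R^{N+2}$. By Fubini's theorem, there is a point $\om$ such that the set $\{h:(0,h)\om\in E\}$ has density at least $\PP(E)$ in a cube of side $R^N$ in $\fa$. Divide this cube into subcubes of side $R^{N-1}$, and pass to the one in which the set has the largest measure. Continue down to side $1$. Pick a point $h_0$ of the set in the last cube, and put $\om_0=(0,h_0)\om\in E$. Call $h$ a \emph{return} if $(0,h)\om_0\in E$.

For $1\le i\le N$, let $w_i$ be the proportion of subcubes of the chosen cube of side $R^i$ that meet the set. Our choices give $\prod_iw_i\ge\PP(E)$. Call $i$ \emph{good} if $w_i\ge R^{-1/2}$. The number of indices that are not good is at most a constant $m_0$, independent of $\kappa$. A slab of width $O(R^{i-1})$ meets only a proportion $O(1/R)$ of the subcubes. So for every good $i$ and every linear map $L$ on $\fa$,
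\begin{equation}\label{returns}
\text{there is a return $h$ with }|h|\lsm R^i\text{ and }|Lh|\gtrsim|L|R^{i-1}.
\end{equation}

For such a return, the points $(0,h)\om_0$ and $\om_0$ are matched. This gives a \emph{basic map} $u\mapsto Mu+h$, with $M\in\MM$, $|M-1|\le R^{-10}$ and $|h|\lsm b/R$. It preserves the function $(x,u)\mapsto\bU((x,u)\om_0)$ on $Q_b$ up to a root mean square error of $\vep$. Let $\varphi$ be a product of $n=O_\kappa(1)$ basic maps and their inverses. All partial products send $|u|\le b/2$ into $|u|\le b$, with Jacobian close to $1$. Therefore
\begin{equation}\label{word}
D_\varphi(\om_0)\lsm n\vep.
\end{equation}
We construct such a product that contradicts Lemma \ref{lem:periods}.

Start with the basic map given by \eqref{returns} for $Lh=\bar h$ and the least good $i\ge2$. It has $|\bar h|\gtrsim R$ and $|h|\le R^{m_0+3}$. Suppose that we have reached $\varphi(u)=Mu+h$. Put $\mu=|M-1|$ and $H=\max(|h|,R^7)$, and let $i$ be the least good index with
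\begin{equation}\label{threshold}
\mu R^i\ge R^{-5}H.
\end{equation}
If there is none, stop. Otherwise \eqref{twist} and \eqref{returns} give a basic map $\varphi_2(u)=M_2u+h_2$ with $|h_2|\lsm R^i$ and $|\overline{(M-1)h_2}|\gtrsim\mu R^{i-1}$. Replace $\varphi$ by the commutator $(\varphi_2\varphi)^{-1}\varphi\varphi_2$. Its linear part $M'$ lies in $\MM$ and satisfies $|M'-1|\lsm R^{-10}\mu$. Its translation part is
\[
h'=(M_2M)^{-1}\big((M-1)h_2-(M_2-1)h\big)=(M-1)h_2+O(\mu R^{i-5}).
\]
Hence $|\bar h'|\gtrsim\mu R^{i-1}\ge R$.

Let $m$ be the number of indices below $i$ that satisfy \eqref{threshold}. None of them is good. We have $|h'|\lsm\mu R^i\le R^{m-4}H$, so $H$ grows by a factor of at most $R^m$. Also $|M'-1|R^i\lsm R^{-9}|h'|$, so at the next step only indices larger than $i$ satisfy \eqref{threshold}. Thus each index that is not good is counted at most once, and the process stops within $N=O(1/\kappa)$ steps.

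At the end, $H\le R^{2m_0+7}$. The largest good index is at least $N-m_0$ and fails \eqref{threshold}. So the final map satisfies
\[
|M-1|\le R^{3m_0+9}/b,\qquad|h|\le R^{2m_0+7},\qquad|\bar h|\gtrsim R.
\]
For small $\kappa$, Lemma \ref{lem:periods} gives $D_\varphi(\om_0)\ge r/10$. But $\varphi$ is a product of at most $4^N$ basic maps and inverses. This contradicts \eqref{word} when $\vep$ is small in terms of $\kappa$.\qed

\subsection{Proof of the corollaries}\label{sec:cors}
\begin{proof}[Proof of Corollary \ref{cor:clt}]
Let $\sigma_0$ be the limiting measure. After discarding terms of small total $L^2$ norm, we may assume that all frequencies lie in a fixed compact subarc. The closure of the translates of $F_n$, with Haar measure, is a stationary field. Its derivatives have bounded second moments, so these fields are tight in $C(\R^2)$. The differences of distinct frequencies are distinct, so their fourth moments are bounded. Every subsequential limit $F$ is therefore stationary with spectral measure $\sigma_0$.

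Let $\chi_R$ be the normalized indicator function of the ball of radius $R$. For fixed $x_0$, the variance of $\int\chi_R(x)F_n(x+x_0)\overline{F_n(x)}\,dx$ equals
\[
\sum_{\xi\ne\xi'}|a_{n,\xi}|^2|a_{n,\xi'}|^2\,|\widehat{\chi_R}(\xi-\xi')|^2.
\]
So the corresponding variance for $F$ is at most $\iint|\widehat{\chi_R}(\xi-\xi')|^2\,d\sigma_0\,d\sigma_0$, which tends to zero as $R\to\infty$. Hence almost every ergodic component of $F$ has spectral measure $\sigma_0$. By Theorem \ref{thm:main}, $F(0)$ is a standard complex Gaussian in almost every component.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:vmvt}]
The assertion about \eqref{twoparam} is Corollary \ref{cor:clt} for the frequencies $((n/X)^l,(n/X)^k)$, which lie on the graph of $u^{k/l}$. Fix all coefficients of $f_X$ except $\alpha_1$ and $\alpha_3$, and apply this assertion with exponents $1$ and $3$. Integrating over the other coefficients shows that $X^{-1/2}f_X$ converges in distribution to the standard complex Gaussian. By Proposition \ref{prop:ui}, the functions $|X^{-1/2}f_X|^p$ are uniformly integrable, so their means converge. For $k\le2$, the range in \eqref{conj} has $s\le k$.
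\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:berry}]
Let $\Gamma$ be the open upper semicircle. Any real linear combination of values of the field is $2\re V$, where $V\in\HH$ is its spectral restriction to $\Gamma$. It is Gaussian by Theorem \ref{thm:main}.
\end{proof}

\appendix
\section{Proof of $\|f_X\|_{L^p}\lsm X^{1/2}$ for $p<k(k+1)$}
\begin{prop}\label{prop:ui}
For $k\ge3$ and $0<p<p_c:=k(k+1)$, the functions $F=X^{-1/2}f_X$ are bounded in $L^p(\T^k)$ uniformly in $X$.
\end{prop}

We iterate on the Lebesgue exponent, as in \cite{CHLMRY}. The truncation by height and the use of a nearly constant square function come from the high-low method of \cite{GMW}.

Fix a prime $q>k$, let $M$ be a power of $q$, and put $\mathbf m(n)=(n,\dots,n^k)$. For $1\le a\le M$, let $\mathcal L_a\subset\Z^k$ be the lattice spanned by the vectors $M^j\mathbf m^{(j)}(a)/j!$ for $1\le j\le k$. If each $g_a$ has its frequencies in $\mathbf m(a)+\mathcal L_a$, then
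\begin{equation}\label{dec}
\Big\|\sum_ag_a\Big\|_{L^{p_c}(\T^k)}\lsm_\vep M^\vep\Big(\sum_a\|g_a\|_{L^{p_c}(\T^k)}^2\Big)^{1/2}.
\end{equation}
This is the decoupling theorem of \cite{BDG} over $\Q_q$, stated in \cite[Section 1.2]{CHLMRY} and \cite[Theorem 6.1]{JL}. To obtain the form \eqref{dec}, apply that theorem on each coset of $(M^{-k}\Z/\Z)^k\subset(\Q_q/\Z_q)^k$ in $\T^k$, and then use Minkowski's inequality.

\begin{proof}[Proof of Proposition \ref{prop:ui}]
The case $p=4$ is elementary. Assume the bound for some $4\le p<p_c$, and put
\[
p'=p+\frac{2(p_c-p)}{p_c-2}.
\]
We show that $|\{|F|>\lambda\}|\lsm_\vep\lambda^{-p'+\vep}$ for $\lambda\ge1$, uniformly in $X$. This gives the bound for every exponent below $p'$. Iterating, we reach every exponent below $p_c$.

Let $M$ be the least power of $q$ with $M\ge\lambda^{2p_c}$. If $M>X$, the claim follows from \eqref{vmvt}. Otherwise write $F=M^{-1/2}\sum_aF_a$, where $F_a$ is $(M/X)^{1/2}$ times the part of $f_X$ with $n\equiv a\pmod M$. An affine change of the summation variable gives $\|F_a\|_{L^p}\lsm1$.

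Put $H=\lambda^{(p_c-4)/(p_c-2)}$ and $G_a=F_a1_{|F_a|>H}$. The function $|F_a|$ is invariant under the annihilator of $\mathcal L_a$. So both $G_a$ and $F_a-G_a$ have their frequencies in $\mathbf m(a)+\mathcal L_a$. By \eqref{dec},
\begin{equation}\label{low}
\Big\|M^{-1/2}\sum_a(F_a-G_a)\Big\|_{L^{p_c}}^{p_c}\lsm_\vep M^\vep H^{p_c-p}.
\end{equation}

Every frequency of $G_a$ begins with $(u,v)$, where $u\equiv a\pmod M$ and $v\equiv u^2\pmod{M^2}$. If two sums of two such frequencies agree, then $2(u_1-u_3)(u_1-u_4)\equiv0\pmod{M^2}$. So the two unordered pairs of residue classes agree. Put $S=M^{-1}\sum_a|F_a|^2$. Parseval's identity gives $\|S-1\|_{L^2}^2\le1/M$. Therefore
\begin{equation}\label{high}
\Big\|M^{-1/2}\sum_aG_a\Big\|_{L^4}^4\le\frac2M\sum_a\int|G_a|^2S\lsm H^{2-p}+\|S\|_{L^2}\|S-1\|_{L^2}\lsm H^{2-p}+M^{-1/2}.
\end{equation}
Combining \eqref{low} and \eqref{high} with Chebyshev's inequality, we obtain
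\[
|\{|F|>\lambda\}|\lsm_\vep M^\vep\lambda^{-p_c}H^{p_c-p}+\lambda^{-4}\big(H^{2-p}+M^{-1/2}\big)\lsm M^\vep\lambda^{-p'}.
\]
Since $M\lsm\lambda^{2p_c}$, this proves the claim.
\end{proof}

\end{document}
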